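\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{maincor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\calv}{\mathcal{V}}

\begin{document}

\title{Covers and mutation generate scissors congruence of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the invariance of scissors congruence classes under mutation. Two hyperbolic $3$-manifolds of finite volume have the same class if and only if they have covers of equal degree which, after a common manifold is added to each, are related by repeated cutting and regluing along quasi-Fuchsian surfaces. Consequently, every real-valued invariant that is multiplicative under covers and unchanged by such regluings is determined by the Bloch invariant. The rational vector space spanned by hyperbolic $3$-manifolds, modulo covers and mutation, is the minus part of the Bloch group of $\overline{\Q}$.
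\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic $3$-manifolds are \emph{scissors congruent} if they can be assembled from the same finite collection of polyhedra. There are two familiar geometric sources of such pairs. One is to take covers of equal degree of a single manifold. The other is mutation, which Ruberman showed to preserve volume \cite{Ru}, and which preserves the Bloch invariant by work of Neumann \cite[Theorem 2.13]{Ne} (see also \cite{Ku}). Mutation has been used to produce large families of equal volume \cite{HM}, \cite{Mi}. Chesebro and DeBlois \cite{CD} constructed link complements whose commensurability classes are separated by their scissors congruence classes, and then needed invariants of another kind, cusp parameters, to separate mutants. Here we show that covers and mutation stably account for all scissors congruences between hyperbolic $3$-manifolds.

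A \emph{hyperbolic manifold} will be complete, orientable, of dimension $3$ and of finite volume. It may have cusps and finitely many components, and it carries no preferred orientation. Let $\calp$ be the scissors congruence group of $\HH$, with ideal vertices allowed. It is a rational vector space \cite[Ch.~8]{Du}. A polyhedral decomposition of $M$ determines its \emph{scissors congruence class} $s(M)\in\calp$. This records exactly the part of the Bloch invariant of $M$ that is negated by complex conjugation \cite{DS}, \cite{NeH}, \cite{NY}.

We use the word mutation in the broad sense. Cut $M$ along finitely many disjoint embedded quasi-Fuchsian surfaces. These may be closed or punctured, and a one-sided surface is allowed if the boundary of its regular neighborhood is quasi-Fuchsian. Each resulting piece has a holonomy group, well defined up to conjugacy in $\mathrm{Isom}(\HH)$. We say that $N$ is obtained from $M$ by a \emph{mutation} if $M$ and $N$ can be cut in this way into pieces with the same list of conjugacy classes. Thus a mutation reassembles the pieces without deforming them.

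\begin{thm}\label{main}
For hyperbolic manifolds $M$ and $N$, the following are equivalent.
\begin{enumerate}
\item $s(M)=s(N)$.
\item There are covers $\widetilde M\to M$ and $\widetilde N\to N$ of the same finite degree, and a hyperbolic manifold $X$, such that a finite sequence of mutations takes $\widetilde M\sqcup X$ to $\widetilde N\sqcup X$.
\end{enumerate}
\end{thm}

The implication from (2) to (1) is essentially that of \cite{Ru} and \cite{Ne}. We know of no earlier result in the other direction. It applies in particular to any two link complements with the same Bloch invariant. It also applies to coincidences of arithmetic origin, such as those forced by Borel's computation of the rank of the Bloch group.

Let $\mathcal H$ be the rational vector space with a generator for each connected hyperbolic manifold, disjoint union being read as addition. We impose the relations $\widetilde M=d\cdot M$ for a cover of degree $d$, and $M=N$ for a mutation.

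\begin{thm}\label{presentation}
The scissors congruence class induces an isomorphism from $\mathcal H$ to the $(-1)$-eigenspace of complex conjugation on the Bloch group $\mathcal B(\overline{\Q})\otimes\Q$.
\end{thm}

\begin{maincor}\label{invariants}
Let $I$ be a real-valued invariant of hyperbolic manifolds that is additive over components, multiplicative under finite covers and unchanged by mutation. Then $I(M)$ is a $\Q$-linear function of $s(M)$.
\end{maincor}

\noindent{\it Remarks.}\ \
1.~It is conjectured that $s(M)$ is determined by the volume of $M$ \cite[\S 2.7]{Ne}. By Theorem \ref{main}, this conjecture says precisely that every coincidence of volumes is explained by covers and mutation as in (2).\smallskip\\
2.~The manifold $X$ cannot be omitted. Take arithmetic manifolds over one complex cubic field $k$, with different quaternion algebras. Since $\mathcal B(k)$ has rank one, suitable multiples of them have the same class. But their algebras ramify at the real place of $k$, so no non-elementary subgroup has invariant trace field $\Q$. Every cutting surface therefore generates the whole invariant quaternion algebra, and covers and mutations preserve this algebra up to complex conjugation.\smallskip\\
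3.~Pieces may be replaced by their mirror images, so our results say nothing about the Chern--Simons invariant. The proof gives no bound on the degree of the covers or on the volume of $X$.\medskip

The paper is organized as follows. In Section \ref{sec:comb} we form a cut-and-paste group $\calk$ of Kleinian groups, a geometric relative of the groups of \cite{KKNO}, and show that equality in $\calk$ implies (2). Section \ref{sec:patterns} introduces the simplest elements of $\calk$, the reflection groups of right-angled circle patterns. In Section \ref{sec:cocycle} we find that the relations among these form a $3$-cocycle on $\mathrm{PSL}_2(K)$, for a number field $K$. This gives a map from $H_3(\mathrm{PSL}_2(K);\Q)$ to $\calk$. In Section \ref{sec:hier} we show that every hyperbolic manifold has a cover in the image of such a map, and deduce the theorems. The argument there rests on the surfaces of Kahn--Markovic \cite{KM} and Cooper--Futer \cite{CF}, and on the subgroup separability proved by Agol \cite{Ag} and Wise \cite{Wi}.

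To give $X$ finite volume we must place our reflection groups in lattices. This is Proposition \ref{closing up}, proved in Section \ref{sec:close}. Covering a conformal boundary with circles and reflecting in them is an idea of Thurston and Brooks \cite{Br}, but Brooks deforms the group and we may not. Instead we match the leftover interstices in pairs by solving linear gluing equations, in the spirit of \cite{KM} and \cite{Ag}. Our way of passing from an invariant measure to a finite gluing follows Bowen \cite{Bow}. The measure describes a cut-and-project set of planes, in the sense of Meyer \cite{Me}, which are kept apart by integrality much as in \cite{AgS}.

\section{Combination}\label{sec:comb}

In this section we reduce Theorem \ref{main} to an identity in a vector space. A \emph{Kleinian group} $\Delta$ is a discrete subgroup of $\mathrm{Isom}(\HH)$, possibly containing torsion and reflections. We write $\Omega(\Delta)$ for its domain of discontinuity and $N(\Delta)=(\HH\cup\Omega(\Delta))/\Delta$. See \cite{Ma} and \cite{Mo} for background. We will often use Thurston's theorem that finitely generated subgroups of a geometrically finite group of infinite covolume are geometrically finite.

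A finitely generated Kleinian group is \emph{quasi-Fuchsian} if its limit set is a Jordan curve and it preserves both complementary domains. Such a group together with one of these domains is a \emph{side}, and the other domain gives the \emph{opposite} side. A \emph{block} is a non-elementary geometrically finite group $B$ for which every component of $\Omega(B)$, with its stabilizer, is a side. For example, a lattice is a block with no sides. A block is \emph{thin} if its limit set is a Jordan curve. Cutting $N(B)$ along disjoint two-sided quasi-Fuchsian suborbifolds produces pieces whose groups are blocks, and we say that $B$ \emph{splits} into these.

\begin{lemma}\label{additive}
The function $s$ extends to conjugacy classes of blocks, so that it is additive under splitting and vanishes on thin blocks.
\end{lemma}

\begin{proof}
Take the alternating rational chains on the union of $\HH$ with the parabolic fixed points of $B$. Let $C_*(B)$ be their coinvariants under $B$, twisted by the orientation character. In degrees at least $2$ this complex computes the twisted homology of $N(B)$ relative to its cusps. Sending a $3$-simplex to its signed convex hull gives a map $C_3(B)\to\calp$ that kills boundaries.

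For each side $U$, with group $\Theta$, choose a fundamental cycle $z_U\in C_2(\Theta)$. By averaging over the finite group of symmetries of $\Theta$, we may make this choice compatible with conjugation and arrange that opposite sides have opposite cycles. The fundamental class of $N(B)$ is represented by a chain $w\in C_3(B)$ with $\partial w=\sum z_U$, summed over the orbits of sides. This chain is unique up to boundaries, since $H_3(C_*(B))=0$ unless $B$ is a lattice. Let $s(B)$ be its image in $\calp$. If $B$ splits, then the sum of the chains of the pieces serves as $w$. If $B$ is thin, we may take $w=0$.
\end{proof}

In particular, mutation preserves $s$. Since $s$ is multiplicative under covers and $\calp$ is torsion-free, (2) implies (1) in Theorem \ref{main}.

A \emph{collection} is a finite formal sum of blocks whose sides have no parabolics. Its \emph{boundary} is the sum of the sides of its blocks, one for each boundary component. We regard this in the rational vector space spanned by conjugacy classes of sides, in which opposite sides are negatives. A collection is \emph{balanced} if its boundary is zero, and a block is \emph{closable} if it occurs in a balanced collection.

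The sides of twice a balanced collection can be matched in opposite pairs. Choose an isometry realizing each match, and glue the orbifolds $N(B)$ by the corresponding homeomorphisms of their boundary components. Discard the components that consist only of thin blocks. We call the result a \emph{closing} of the collection. The chosen isometries give each component a holonomy representation. Below, $h_U(x)$ is the visual measure of $U\subset\partial\HH$ from $x\in\HH$, normalized to have total mass $1$. Its level sets play the same role here as in \cite{Mo} and \cite{AC}.

\begin{lemma}\label{gluing}
The holonomy of a component of a closing is an isomorphism onto a lattice. Every orientable manifold that finitely covers the component is homeomorphic to the corresponding hyperbolic manifold.
\end{lemma}

\begin{proof}
Each vertex $v$ of the Bass--Serre tree determines a conjugate $B_v$ of a block. The edges $e$ leaving $v$ correspond to the components $U_e$ of $\Omega(B_v)$, and reversing $e$ replaces $U_e$ by its opposite. Along a reduced edge path the domains $U_e$ are therefore nested. It follows that the open sets
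$$O_v=\{x\in\HH\mid h_{U_e}(x)<1/2\text{ for every $e$ leaving $v$}\}$$
are pairwise disjoint. If $B_v$ is not thin then the closed sets $\{h_{U_e}\geq1/2\}$ are disjoint, proper and locally finite, so $O_v\neq\emptyset$. An element whose holonomy is close to the identity must then fix $v$. Hence the holonomy is discrete and faithful.

An orientable manifold cover is irreducible with toral ends, so it has Euler characteristic zero and the image is a lattice. If any gluing has taken place then the cover is Haken, and the last assertion follows from \cite{Wa}.
\end{proof}

\begin{dfn}
Let $\calk$ be the rational vector space spanned by the conjugacy classes $[B]$ of closable blocks, modulo the relations expressed by the following \emph{moves}.
\begin{enumerate}
\item[(a)] Split a block along closed suborbifolds.
\item[(b)] Delete a thin block.
\item[(c)] If the interior of $N(B)$ contains a non-separating two-sided quasi-Fuchsian suborbifold, possibly punctured, replace two copies of $B$ by the double cover dual to it.
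\end{enumerate}
\end{dfn}

Moves preserve the boundary. Thus if the blocks on one side of a move are closable, so are those on the other. The two sides of (c) split into the same blocks, so Lemma \ref{additive} gives a linear map $s\co\calk\to\calp$.

\begin{lemma}\label{reduction}
If $[M]=[N]$ in $\calk$, then $M$ and $N$ satisfy (2) of Theorem \ref{main}.
\end{lemma}

\begin{proof}
After clearing denominators, there are $n>0$ and a collection $x$ of closable blocks such that finitely many moves and their inverses take $nM+x$ to $nN+x$. Enlarge $x$ so that it is balanced, double all the collections, and let $X_0$ be a closing of $2x$.

The collections on the two sides of a move (a) or (b) have a common closing. Those on the two sides of (c) have closings that split into the same blocks. Any two closings of one collection split into the same blocks, apart from thin ones. We obtain a sequence of orbifolds from $2nM\sqcup X_0$ to $2nN\sqcup X_0$, in which consecutive terms split into the same non-thin blocks.

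All the groups and conjugating isometries involved lie in one finitely generated subgroup of $\mathrm{Isom}(\HH)$. By Selberg's lemma this has a finite quotient with torsion-free, orientation-preserving kernel. Pass to the induced principal covers, which may be disconnected. These are manifolds, and consecutive ones still split into the same non-thin blocks. The thin pieces are $I$-bundles, and they can be absorbed into regular neighborhoods of the cutting surfaces.
\end{proof}

\section{Circle patterns}\label{sec:patterns}

This section describes the blocks to which all others will be reduced. A \emph{pattern} is a set of closed round discs in $\partial\HH$, any two of which are disjoint or have orthogonal boundaries, and no three of which meet pairwise. Patterns are finite unless we say otherwise. We identify a pattern $P$ with its nerve, a planar graph. This has no cycle of length less than $5$, since two circles orthogonal to the same pair of disjoint circles must cross. An \emph{interstice} is a component of the complement of the open discs.

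The reflections in the circles of $P$ generate a convex cocompact right-angled Coxeter group $W_P$. It has a fundamental polyhedron $\Pi_P$, the complement of the open half-spaces over the discs. By a \emph{circuit} we mean an oriented cycle of the nerve without chords. A circuit $c$ is itself a pattern, with a left and a right interstice. The group $W_c$ is quasi-Fuchsian, and the $W_c$-translates of the left interstice fill a side $U_c$. We write $\bar c$ for the reverse of $c$, and $P_c$ for the pattern consisting of $c$ and the discs of $P$ to its left.

Call $P$ \emph{proper} if each interstice is bounded by a circuit. Equivalently, its nerve is not a clique and is not separated by a clique (the empty set, a vertex or an edge). Then $W_P$ is a block, with sides $U_c$ for the circuits $c$ that have an interstice of $P$ on their left. Let $\partial P$ be the sum of these circuits.

Fix a real number field $F$ containing $\sqrt2$, and put $K=F(i)$ and $G=\mathrm{PSL}_2(K)$. The Hermitian $2\times2$ matrices over $K$ form a quadratic space over $F$, with form $q=-\det$. A vector $v$ with $q(v)>0$ defines a disc. Orthogonal vectors define orthogonal discs, and the circles of $v$ and $v'$ meet if and only if $\langle v,v'\rangle^2\leq q(v)q(v')$. We call the disc of $v$ \emph{admissible} if its circle misses $\mathbb P^1(K)$, that is, if $q(v)$ is not a norm from $K$. Distinct admissible circles are never tangent, since a point of tangency would lie in $\mathbb P^1(K)$.

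\begin{dfn}\label{rich}
A set $\calc$ of admissible discs, closed under passing to the complementary disc, is \emph{rich} if it has these properties.
\begin{enumerate}
\item $\calc$ is dense in the space of discs.
\item For $D\in\calc$, the members of $\calc$ orthogonal to $D$ are dense among the discs orthogonal to $D$.
\item Let $D,D'\in\calc$ be disjoint, and let an arc join them in their complement. Then any neighborhood of the arc contains discs $E_1,\dots,E_n\in\calc$ such that $D,E_1,\dots,E_n,D'$ is a \emph{chain}, that is, a pattern whose nerve is this path.
\end{enumerate}
\end{dfn}

\begin{lemma}\label{admissible}
The set of all admissible discs is rich.
\end{lemma}

\begin{proof}
Suppose a nondegenerate subspace is isotropic at a prime of $F$ that is inert in $K$. By weak approximation, its vectors $v$ for which $q(v)$ has odd valuation at that prime are dense in its real span. For these, $q(v)$ is not a norm. Every nondegenerate subspace of dimension at least $3$ is isotropic at almost all primes, which gives (1) and (2).

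For (3), start with a chain of real discs with $n\geq 3$ odd. The orthogonal complement of vectors $v$ and $v'$ is isotropic at a prime if $q(v)q(v')-\langle v,v'\rangle^2$ is a nonzero square there. For fixed $v'$ this is a form of rank $3$ in $v$, so it takes such values at almost every prime. Use weak approximation, with a separate inert prime for each condition, to perturb $E_2,E_4,\dots,E_{n-1}$ in turn. We may make them admissible, and arrange that consecutive terms of $D,E_2,\dots,E_{n-1},D'$ have an orthogonal complement that is isotropic at an inert prime. Now choose the odd-numbered discs in these complements.
\end{proof}

A pattern is \emph{modelled on} an embedded piecewise smooth graph if its nerve is obtained by subdividing every edge, and its union is a regular neighborhood of a slight isotope of the graph. It is \emph{fine} if the discs and the isotopy are small. A rich set contains arbitrarily fine patterns modelled on any finite graph. Suppose finitely many circles from $\calc$ are given, in general position with respect to the graph. By (2) we can make the pattern \emph{cross them neatly}. This means that one disc at each crossing is orthogonal to the circle there, that these discs are pairwise disjoint, and that there are no other intersections with the circles.

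Our cellulations have embedded closed cells, so a pattern modelled on the $1$-skeleton of a cellulation has interstices bounded by circuits. In the same way we may \emph{subdivide} any interstice of a $\calc$-pattern into interstices bounded by circuits, by adding chains along the interior edges of a fine cellulation. In particular, every $\calc$-pattern lies in a proper one. Subdivisions of different interstices do not interfere, because discs orthogonal to a circle that meet on one side of it also meet on the other.

For a pattern $P$, let $R_0(P)$ and $R_1(P)$ be the rational chain groups of its nerve. Let $R_2(P)$ be spanned by its circuits, with $\bar c=-c$, and let $R_3(P)$ be the kernel of $R_2(P)\to R_1(P)$. Circuits span the cycle space, so $R_*(P)$ is acyclic when $P$ is connected. If $P\subset P'$ then $R_*(P)\subset R_*(P')$.

\begin{lemma}\label{span}
If $P$ is proper, then $R_3(P)$ is spanned by the $\partial A$ for proper $A\subset P$.
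\end{lemma}

\begin{proof}
Each $P_c$ is proper, and $c+\partial P_c$ is a sum of circuits bounding interstices of $P$. A combination of such circuits lies in $R_3(P)$ only if it is a multiple of $\partial P$.
\end{proof}

We defer the proof of the next result to Section \ref{sec:close}. That proof uses nothing from Sections \ref{sec:cocycle} and \ref{sec:hier}.

\begin{prop}\label{closing up}
If $A$ is a proper admissible pattern, then $W_A$ is closable.
\end{prop}

\section{A cocycle}\label{sec:cocycle}

Here we construct the map $H_3(G;\Q)\to\calk$. All patterns in this section are admissible. For such a pattern $P$, let $[P]\in\calk$ be the sum of the $[W_A]$ over the maximal proper subpatterns $A\subset P$. A circuit has $[c]=0$, since $W_c$ is thin.

\begin{lemma}\label{cut circuit}
If $c$ is a circuit of $P$, then $[P]=[P_c]+[P_{\bar c}]$.
\end{lemma}

\begin{proof}
Distinct maximal proper subpatterns meet in a clique. Thus $c$ lies in exactly one of them, say $A$, and each of the others lies on one side of $c$. The maximal proper subpatterns of $P_c$ are $A_c$ and those others that lie to the left. Finally, $W_A=W_{A_c}*_{W_c}W_{A_{\bar c}}$ is the splitting along a polygon in $\Pi_A$ whose sides lie on the faces indexed by $c$.
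\end{proof}

For an interstice $Q$ of $P$, put $\omega_Q(c)=1/2$ if $Q$ is to the left of $c$, and $\omega_Q(c)=-1/2$ otherwise. If $x=\sum a_cc$ lies in $R_3(P)$, then $\omega_Q(x)$ does not change as $Q$ crosses an edge. So it has a value $\omega(x)$ independent of $Q$. Define
$$\kappa(x)=\omega(x)[P]-\sum a_c\left([P_c]-\tfrac12[P]\right).$$
By Lemma \ref{cut circuit} this respects $\bar c=-c$. If $P$ is proper with $n$ interstices, then $\omega(\partial P)=1-n/2$, and so
\begin{equation}\label{kappa}
\kappa(\partial P)=[P].
\end{equation}
Moreover, $\kappa(x)$ does not depend on the pattern containing $x$. To see this, add a disc that meets the interstice $Q$, and let $\delta$ be the change in $[P]$. By Lemma \ref{cut circuit}, $[P_c]-\frac12[P]$ changes by $\omega_Q(c)\delta$, so the changes in the two terms of $\kappa(x)$ cancel.

To make stabilizers finite, we \emph{mark} each disc with an element of $G$, and let $G$ act on the marks by left multiplication. Let $\caln$ be the order complex of the poset of nonempty connected marked patterns.

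\begin{lemma}\label{acyclic}
The reduced homology of $\caln$ vanishes in degrees at most $3$.
\end{lemma}

\begin{proof}
A given cycle involves a finite set $\cald$ of marked discs. Their circles divide the sphere into regions. Draw a graph with a vertex in each region and an edge across each arc between regions. Let $P_0$ be a fine marked pattern modelled on this graph and crossing the circles neatly.

Suppose $P$ and $T$ are disjoint subsets of $\cald$ whose union is a pattern, with $|T|\leq4$. Let $\nu(P,T)$ consist of $P$ and those discs of $P_0$ that are contained in no disc of $P\cup T$. This is a pattern, and we claim that it is connected. Since $T$ has no cycles, the complement of its union is connected. Represent each region of that complement by a disc of $P$ containing it, if there is one, and otherwise by its vertex disc in $P_0$. The representatives of adjacent regions are joined in $\nu(P,T)$, by a chain of $P_0$, by half of one, or within $P$. Every disc of $\nu(P,T)$ is joined to a representative, so the claim follows.

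Let $J\subset[0,1]^{\cald}$ be the cube complex of points whose support is a pattern, possibly empty. A pair $(P,T)$ indexes the cube on which the coordinates in $P$ equal $1$, those in $T$ vary, and the rest vanish. Passing to a face enlarges $\nu(P,T)$. So $\nu$ defines a simplicial map from the barycentric subdivision of the $4$-skeleton $J^{(4)}$ to $\caln$.

For a pattern $A\subset\cald$, let $J_A$ be the subcomplex on which the coordinates in $A$ equal $1$. Both $J$ and $J_A$ are star-shaped, so their $4$-skeleta are acyclic through degree $3$. By the acyclic carrier theorem there is a chain map $\lambda$ that takes each simplex $A_0\subset\dots\subset A_k$ of patterns in $\cald$, with $k\leq3$, into $J_{A_0}^{(4)}$. Both $\nu\lambda$ and the inclusion take this simplex into the cone of patterns containing $A_0$, so they are chain homotopic. But $\nu\lambda$ factors through $J^{(4)}$.
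\end{proof}

It follows that $H_3(G;\Q)$ is the third homology of the rational coinvariants $C_*(\caln)_G$. Let $R_*$ be the union of the $R_*(P)$ over marked patterns. Acyclic carriers, with averaging over stabilizers, give an equivariant augmentation-preserving chain map $\phi\co C_*(\caln)\to R_*$ that takes a simplex with largest pattern $P$ into $R_*(P)$. It is unique up to a chain homotopy with the same properties. Since $R_4=0$, the composition $\kappa\phi$ is an invariant $3$-cocycle. It defines a linear map
$$\Phi\co H_3(G;\Q)\longrightarrow\calk,$$
independent of the choice of $\phi$. Let $\sigma\co H_3(G;\Q)\to\calp$ be the usual map, obtained by straightening simplices.

\begin{prop}\label{Phi}
The map $\Phi$ has the following properties.
\begin{enumerate}
\item If the $A_j$ are proper marked patterns and $\sum a_j\partial A_j=0$ in $(R_2)_G$, then $\sum a_j[A_j]$ lies in the image of $\Phi$.
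\item $s\circ\Phi=\sigma$.
\item $\Phi$ vanishes on the kernel of $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A circuit $c$, with its vertices and edges, spans a disc $\psi(c)$ in $\caln$. We may assume no $A_j$ is a circuit. Let $\psi(A_j)$ be the cone from $A_j$ over the $2$-cycle $\psi(\partial A_j)$. By hypothesis $\sum a_j\psi(A_j)$ is a cycle of $C_*(\caln)_G$. The carrier condition forces $\phi$ to take a vertex to itself and a subdivided edge to that edge. Hence $\phi\psi(c)=c$ and $\phi\psi(A_j)=\partial A_j$. Now apply (\ref{kappa}).

(2) Equivariantly choose a point of $\HH$ for each marked disc, edge and circuit. Take the point of a disc on its plane, and the point of an edge on the intersection of its two planes. Coning from these points gives an equivariant chain map $j$ from $R_{\leq2}$ to geodesic chains. For $x\in R_3$, let $s'(x)\in\calp$ be the class of any geodesic chain bounded by $j(x)$. Then $s'\phi$ is a straightening of the $3$-simplices of $\caln$, so it induces $\sigma$.

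The polygon $j(c)$ has its sides on the planes of $c$, so it is a fundamental cycle in $C_2(W_c)$. Write $j(c)-z_{U_c}=\partial u$, and let $t(c)\in\calp$ be the class of $u$. This defines a $G$-invariant linear map $t\co R_2\to\calp$. For proper $A$, the definition of $s$ gives $s(W_A)=s'(\partial A)-t(\partial A)$. By Lemma \ref{span} and (\ref{kappa}), $s\kappa=s'-t$ on all of $R_3$. The image under $\phi$ of a $3$-cycle of $C_*(\caln)_G$ is zero in $(R_2)_G$, so $t$ vanishes on it.

(3) Complex conjugation acts on marked patterns and normalizes $G$. It preserves $[P]$ and exchanges left and right, so it negates $\kappa$. By the uniqueness of $\phi$ we have $\Phi(\bar\alpha)=-\Phi(\alpha)$. Now $H_3(G;\Q)$ injects into $H_3(\mathrm{PSL}_2(\C);\Q)$ \cite[Theorem 2.3]{Ne}, and on the latter the kernel of $\sigma$ is the subspace fixed by conjugation \cite{DS}. Thus $\sigma(\alpha)=0$ implies $\alpha=\bar\alpha$, and hence $\Phi(\alpha)=0$.
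\end{proof}

\section{Hierarchies}\label{sec:hier}

We now express a cover of a given manifold in terms of patterns, by following a hierarchy and capping each new piece of boundary with discs.

Throughout, $\Delta<G$ is torsion-free and geometrically finite, possibly elementary, and all its cusps have rank two. Let $P$ be a $\Delta$-invariant admissible marked pattern, modelled on the lift to $\Omega(\Delta)$ of a cellulation of $\partial N(\Delta)$. By the polyhedron theorem, $\Delta$ and the reflections in $P$ generate a block $B(\Delta,P)$. Its orbifold is $N(\Delta)$ with the half-balls over the discs removed and the new faces mirrored. Let $b(\Delta,P)\in(R_2)_G$ be the sum of the circuits around the interstices, one from each $\Delta$-orbit.

Say that $(\Delta,P)$ is \emph{planar} if there are proper finite marked patterns $A_j$ and rational numbers $a_j$ with
$$b(\Delta,P)=\sum a_j\,\partial A_j\qquad\text{and}\qquad[B(\Delta,P)]=\sum a_j[A_j].$$
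By Proposition \ref{closing up}, the first equation implies that $B(\Delta,P)$ is closable, so the second makes sense. Say that $\Delta$ is \emph{planar} if, for each cellulation, $(\Delta,P)$ is planar for every sufficiently fine $P$ modelled on it. The trivial group is planar.

If $P'$ subdivides the interstices of $P$, then $B(\Delta,P')$ splits into $B(\Delta,P)$ and the groups of the finite patterns $P'_c$, where $c$ runs over the circuits in $b(\Delta,P)$. Likewise $b(\Delta,P')=b(\Delta,P)+\sum\partial P'_c$. So subdivision changes $[B]$ and $b$ only by matching terms of the allowed kind. Note also that, given a refinement of a cellulation, every sufficiently fine pattern modelled on the original extends to a fine pattern modelled on the refinement.

\begin{lemma}\label{cusp}
A parabolic group $\Delta$ of rank two is planar.
\end{lemma}

\begin{proof}
Conjugate $\Delta$ to a lattice of translations. Refine the given cellulation so that its $1$-skeleton $\mathfrak g$ contains simple closed curves representing a basis of $\Delta$. Over the chain along either curve lies a punctured quasi-Fuchsian polygon. Two applications of move (c) therefore replace four copies of $B(\Delta,P)$ by $B(2\Delta,P)$.

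Let $g(w)=w/2+w_0$, with $w_0\in K$ chosen so that $g\mathfrak g$ is transverse to $\mathfrak g$. Then $g\in G$ conjugates $B(2\Delta,P)$ to $B(\Delta,gP)$, and $b(\Delta,gP)=4b(\Delta,P)$. Choose a third graph $\mathfrak h$ in general position, so that $\mathfrak h$, $\mathfrak h\cup\mathfrak g$ and $\mathfrak h\cup g\mathfrak g$ all cellulate $\C/\Delta$. If $P$ is fine enough, there is a pattern $P''$ modelled on $\mathfrak h$ that uses a disc of $P$ at each crossing with $\mathfrak g$, and a disc of $gP$ at each crossing with $g\mathfrak g$. Then
$$P\subset P\cup P''\supset P''\subset gP\cup P''\supset gP$$
are subdivisions. Hence $4b(\Delta,P)-b(\Delta,P)=\sum a_j\partial A_j$ and $4[B(\Delta,P)]-[B(\Delta,P)]=\sum a_j[A_j]$ for suitable $A_j$ and $a_j$. Divide by $3$.
\end{proof}

\begin{lemma}\label{step}
Let $\Sigma\subset N(\Delta)$ be a compact, connected, properly embedded, two-sided, $\pi_1$-injective surface other than a sphere, whose group $\Delta_\Sigma$ is convex cocompact. If $\Delta_\Sigma$ and the groups $\Delta_i$ of the components of $N(\Delta)-\Sigma$ are planar, then so is $\Delta$.
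\end{lemma}

\begin{proof}
The closure of a lift of $\Sigma$ meets $\partial\HH$ in a Jordan curve, made of its boundary and the limit set of $\Delta_\Sigma$. The two complementary domains cover copies $\Sigma^\pm$ of $\Sigma$, and $\partial N(\Delta_\Sigma)=\Sigma^+\cup\Sigma^-$. The domain $\Omega(\Delta_i)$ consists of the part of $\Omega(\Delta)$ in a lift of the $i$th component, together with the Jordan domain beyond each adjacent lift of $\Sigma$. Thus $\bigsqcup\partial N(\Delta_i)$ is obtained by cutting $\partial N(\Delta)$ along $\partial\Sigma$ and inserting $\Sigma^\pm$. Since $\Delta_\Sigma$ has no parabolics, the cusps of the $\Delta_i$ have rank two.

Make $\partial\Sigma$ transverse to the given cellulation, refine the cellulation to contain it, and extend it over $\Sigma^\pm$. Take a sufficiently fine $P$ on $\partial N(\Delta)$ and extend it over $\Sigma^\pm$. This gives patterns $P_i$ for the $\Delta_i$ and $P_\Sigma$ for $\Delta_\Sigma$, and counting cells gives
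$$b(\Delta,P)=\sum_i b(\Delta_i,P_i)-b(\Delta_\Sigma,P_\Sigma).$$
The boundary of $\Sigma$ is now covered by mirrors, so $\Sigma$ becomes a closed quasi-Fuchsian suborbifold. Along it $B(\Delta,P)$ splits into blocks $B_i$, and $B(\Delta_\Sigma,P_\Sigma)$ splits into two blocks $B^\pm$, which carry the discs on $\Sigma^\pm$. The $B(\Delta_i,P_i)$ together split into the $B_i$, $B^+$ and $B^-$. So the displayed identity also holds with $[B]$ in place of $b$.
\end{proof}

\begin{prop}\label{image}
If $\Lambda<G$ is a torsion-free lattice, then it has a subgroup $\Lambda'$ of finite index with $[\Lambda']$ in the image of $\Phi$.
\end{prop}

\begin{proof}
Applying Lemma \ref{step} to discs shows that Schottky groups are planar. Applying it to an annulus then shows that quasi-Fuchsian closed surface groups are planar. So the hypothesis that $\Delta_\Sigma$ is planar is always satisfied.

By \cite[Theorem 1.1]{CF}, any two planes at positive distance in $\HH$ are separated by a lift of a closed immersed quasi-Fuchsian surface in $\HH/\Lambda$. In particular, the endpoints of any geodesic are separated by the limit circle of such a lift. This condition is open, so finitely many surfaces suffice for all geodesics that meet the complement of the cusps. By separability \cite{Ag}, \cite{Wi} and \cite{Sc}, there is a normal subgroup $\Lambda'$ of finite index for which every elevation of these surfaces is homotopic to a two-sided embedding. We obtain finitely many actions of $\Lambda'$ on trees, with convex cocompact edge groups. Cusp groups fix vertices in all the trees, while every loxodromic element acts without a fixed point on one of them.

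The first action is dual to a system of compact, two-sided, $\pi_1$-injective surfaces, whose groups fix edges and whose complementary components have groups that fix vertices \cite[\S 2]{Sh}. Cut along these one at a time. Repeat in each resulting piece with the second action, and so on. Every surface used has a convex cocompact group. The final groups contain no loxodromics, so each is trivial or parabolic of rank two. By Lemmas \ref{cusp} and \ref{step}, $\Lambda'$ is planar. Its pattern is empty and $b(\Lambda',\emptyset)=0$, so Proposition \ref{Phi}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $s(M)=s(N)$. Choose $F$ so large that the groups of all components of $M$ and $N$ are conjugate into $G$. By Proposition \ref{image}, after replacing $M$ and $N$ by covers of a common degree we have $[M]=\Phi(\alpha)$ and $[N]=\Phi(\beta)$. Proposition \ref{Phi}(2) gives $\sigma(\alpha-\beta)=0$, and then (3) gives $[M]=[N]$. Now apply Lemma \ref{reduction}. The converse was noted below Lemma \ref{additive}.
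\end{proof}

\begin{proof}[Proof of Theorem \ref{presentation} and Corollary \ref{invariants}]
Theorem \ref{main} says that $s\co\mathcal H\to\calp$ is well defined and injective, which gives the corollary. The eigenspace in Theorem \ref{presentation} is identified in $\calp$ with the union, over $F$, of the images of $\sigma$ \cite{DS}. By Propositions \ref{image} and \ref{Phi}(2) it contains $s(\mathcal H)$.

Conversely, let $\alpha\in H_3(G;\Q)$. By Lemma \ref{span} and (\ref{kappa}), a positive multiple of $\Phi(\alpha)$ has the form $[x]-[y]$, where $x$ and $y$ are collections of closable blocks with the same boundary. Choose $w$ so that $x+w$ and $y+w$ are balanced. Their closings are finitely covered by hyperbolic manifolds, so $\sigma(\alpha)=s\Phi(\alpha)$ lies in $s(\mathcal H)$.
\end{proof}

\section{Closing up}\label{sec:close}

This section proves Proposition \ref{closing up}. Fix a proper admissible pattern $A$, which we may assume is not a circuit. We will build a compact orbifold whose boundary components come from a fixed finite list, and which contains far more copies of certain patterns than it has boundary components. Cutting out some of these copies and adding others will allow the boundary to be glued up.

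\subsection{Labels}
Let $S$ consist of the archimedean places of $F$ and two primes that split in $K$. Let $\Gamma$ be $\mathrm{SL}_2$ of the ring of $S$-integers of $K$. Then $\Gamma$ is a lattice in $\mathrm{SL}_2(\C)\times H$, where $H$ is the product of the groups at the other places of $K$ over $S$. The group $H$ acts properly and cocompactly on a product $Y$ of hyperbolic spaces and four trees. Fix $x_0=(0,1)$ in the upper half-space and a point $y_0\in Y$. We use the following standard consequences of reduction theory and strong approximation \cite{Bo}, \cite{PR}.

\begin{itemize}
\item $\Gamma$ is dense in $\mathrm{SL}_2(\C)$.
\item $\Gamma$ acts cocompactly on the complement $Z\subset\HH\times Y$ of an invariant family of disjoint horoballs $\{b_p<0\}$, $p\in\mathbb P^1(K)$. Here $b_p$ is a combination, with fixed positive coefficients, of Busemann functions at $p$ on the factors.
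\item If $D$ is admissible with vector $v$, then the stabilizer $\Gamma_v$ is cocompact in the stabilizer of $v$ in $\mathrm{SL}_2(\C)\times H$, and dense in the stabilizer of $D$ in $\mathrm{SL}_2(\C)$. This holds because $\mathrm{SU}(v)$ is anisotropic over $F$ and isotropic at the split primes.
\end{itemize}

Given $\epsilon>0$, the first two facts provide $r$ with this property: whenever $g\in\mathrm{SL}_2(\C)$ and $(gx_0,y)\in Z$, there is $\gamma\in\Gamma$ with $g^{-1}\gamma$ within $\epsilon$ of the identity and $d(\gamma y_0,y)\leq r$. We call $\gamma$ a \emph{label} for $(g,y)$. Since $\Gamma$ is discrete in the product, if $\gamma$ and $\gamma'$ label pairs a bounded distance apart, then $\gamma^{-1}\gamma'$ lies in a finite set depending only on $\epsilon$ and the bound.

\begin{lemma}\label{push}
There is a constant $L$, depending only on $\Gamma$, with the following properties.
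\begin{enumerate}
\item For each $y\in Y$ there is an $L$-Lipschitz map $y'\co\HH\to Y$ with graph in $Z$, such that $d(y,y'(x))\leq L\,d((x,y),Z)$.
\item Let $y$ be a continuous map from a closed square in $\C$ to $Y$, and write $x_w=(w,\delta)$. For all small $\delta$ there is a map $y'$ on the square with $(x_w,y'(w))\in Z$, with $d(y'(w),y'(w'))\leq L$ for $|w-w'|\leq2\delta$, and with
$$d(y(w),y'(w))\leq L+L\,d\big((x_w,y(w)),Z\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), fix a tree factor, and for each $p$ choose a ray in it leading from the coordinate of $y$ away from $p$. If $b_p(x,y)<0$, move this coordinate along the ray until $b_p=0$. The distance moved is proportional to $|b_p|$. The estimates follow because the $b_p$ are uniformly Lipschitz and the horoballs are disjoint.

For (2), make $y$ piecewise linear in three of the tree factors, and round these coordinates to nearest vertices. By general position, the three graphs along which they jump have no common point. So on any set of small enough diameter, one of them is constant. Since $y$ is bounded, the set $\{w\mid b_p(x_w,y(w))<0\}$ lies in the slice at height $\delta$ of a horoball in $\HH$. For $p\neq\infty$ these horoballs have bounded Euclidean diameter, because the original horoballs miss the one at $\infty$. The sets therefore have diameter $O(\sqrt\delta)$, uniformly in $p$, and the set for $p=\infty$ is empty when $\delta$ is small. On each of them, push a constant coordinate as in (1).
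\end{proof}

\subsection{Finitely many interstices}

\begin{lemma}\label{finite rich}
There is a rich set $\calc\supset A$ that is a finite union of $\Gamma$-orbits.
\end{lemma}

\begin{proof}
Fix a small admissible disc $D_0$ centered at $0$, and call its $\Gamma$-translates \emph{standard}. Fix $\epsilon$ much smaller than its radius, and let $r_1$ be large in terms of $\epsilon$ and $\Gamma$. Let $T$ be the finite set of $t\in\Gamma$ that are within $10\epsilon$ of $w\mapsto w+1$ and move $y_0$ by at most $r_1$. For each $t\in T$, use Lemma \ref{admissible} to join $D_0$ to $tD_0$ by a fine chain along a straight segment. Also join each disc of $A$ to a standard disc by a chain. Let $\calc$ consist of the orbits of all these discs and their complements. Properties (1) and (2) of Definition \ref{rich} follow from the density of $\Gamma$ and of the $\Gamma_v$.

We prove (3). Each member of $\calc$ is linked to a standard disc by a sequence of orthogonal discs. By the density of stabilizers, each disc of such a sequence can be moved to be arbitrarily small and to lie anywhere on the circle of its predecessor. After adding a few discs at the ends of the arc, we may thus assume that each of $D$ and $D'$ is orthogonal to some standard disc. We may also assume that the arc is smooth, lies in $\C$, and is perpendicular to both circles. Divide it into steps of length $\delta$ at points $w_0,\dots,w_n$. Let $g_k(w)=w_k+\delta u_kw$, where $u_k$ is the unit tangent at $w_k$.

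Let $v$ be the vector of $D$. Choose $\gamma$ with $\gamma D_0$ orthogonal to $D$. Adjusting it by the stabilizer of $D_0$, we may make $\gamma^{-1}D$ close to the left half-plane. By the cocompactness and density of $\Gamma_v$, there is $\gamma_0\in\Gamma_v\gamma$ with $g_0^{-1}\gamma_0$ within $\epsilon$ of the identity, and with $\gamma_0y_0$ bounded as $\delta\to0$. Choose $\gamma_n$ for $D'$ in the same way. Pass to a sequence $\delta\to0$ along which $\gamma_0y_0$ and $\gamma_ny_0$ converge, and let $y$ be a continuous map taking the limiting values at the ends of the arc.

Apply Lemma \ref{push}(2), and for $0<k<n$ let $\gamma_k$ label $(g_k,y'(w_k))$. For small $\delta$, every $\gamma_k^{-1}\gamma_{k+1}$ lies in $T$. The discs $\gamma_kD_0$, and the translates of the chosen chains between them, form the required chain.
\end{proof}

Fix this $\calc$, and choose vectors for its discs equivariantly. These lie in a finitely generated module over the $S$-integers of $F$. To each $D\in\calc$, with vector $v$, attach a connected metric neighborhood $Y_D\subset Y$ of an orbit of $H_v$, depending $H$-equivariantly on $v$. By Witt's theorem the orthogonal pairs in $\calc$ fall into finitely many $H$-orbits. We may therefore take the neighborhoods so large that $Y_D\cap Y_E\neq\emptyset$ when $D$ and $E$ are orthogonal. We will use the following observation.

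\begin{itemize}
\item[$(*)$] If $x$ is a bounded distance from the plane of $D\in\calc$, and $y$ is a bounded distance from $Y_D$, then $(x,y)$ is a bounded distance from $Z$. If $\gamma$ labels a point a bounded distance from $(x,y)$, then $\gamma^{-1}D$ lies in a finite set depending only on the bounds.
\end{itemize}
The first statement holds because $\Gamma_v$ is cocompact. The second holds because $\gamma^{-1}v$ is bounded at every place of $S$.

A \emph{model star} is a cellulated disc in $\C$, consisting of the $2$-cells around an interior vertex at $0$.

\begin{lemma}\label{net}
Fix finitely many model stars. There is $\epsilon>0$ such that, for all finite sets $T\subset\Gamma$ and $\calv\subset\calc$, some finite set $\mathcal E\subset\calc$ has the following property. Suppose we are given a cellulated domain, a family of circles, and elements $\gamma_v\in\Gamma$ for the vertices $v$, such that:
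\begin{itemize}
\item $\gamma_v^{-1}$ takes the star of $v$ to within $\epsilon$ of a model;
\item $\gamma_v^{-1}\gamma_w\in T$ for each vertex $w$ of this star; and
\item each given circle that meets a fixed neighborhood of the star bounds a disc of $\gamma_v\calv$.
\end{itemize}
Then there is a $\calc$-pattern, modelled on the $1$-skeleton and crossing the circles neatly, whose discs along the star of $v$ belong to $\gamma_v\mathcal E$. It is given by a local rule in the data.
\end{lemma}

\begin{proof}
Choose a tiny disc $D_*\in\calc$ near $0$ that misses the circles of $\calv$, and place $\gamma_vD_*$ at $v$. In each model, reserve disjoint strips that leave $D_*$ and follow the first third of each edge. If $\epsilon$ is small in terms of the models, the strips at the two ends of each edge can be joined along its middle third, so that different edges get disjoint strips. Run a chain along each strip, crossing the circles neatly. Viewed through $\gamma_v^{-1}$, the problem of choosing this chain depends only on the two models, the edge, an element of $T$ and a subset of $\calv$. Fix one solution for each of these finitely many cases.
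\end{proof}

\begin{lemma}\label{finite list}
There is a finite set $\calq$ of $\Gamma$-orbits of circuits such that every interstice of every $\calc$-pattern can be subdivided, using discs of $\calc$, into interstices bounded by circuits in $\calq$.
\end{lemma}

\begin{proof}
Move the interstice $Q$ into a square in $\C$. Define a continuous map $y$ on $\partial Q$ that takes each side on $\partial D$ into $Y_D$. This is possible at the corners by our choice of the $Y_D$. Extend $y$ over the square, using that $Y$ is contractible. For small $\delta$, apply Lemma \ref{push}(2) and label each vertex $v$ of the grid $\delta\mathbb Z^2$, using $w\mapsto v+\delta w$ and $y'(v)$.

By that lemma and $(*)$, the hypotheses of Lemma \ref{net} hold near $Q$ for the grid and the circles bounding $Q$. The sets $T$ and $\calv$ do not depend on $Q$; only $\delta$ does. Add those discs of the resulting pattern that meet $Q$. They cut $Q$ into interstices, each lying near one square of the grid and bounded by a $\Gamma$-translate of a subset of a fixed finite set. These fall into finitely many orbits, independently of $Q$. Fix a subdivision of one interstice from each orbit, and let $\calq$ consist of the orbits of the circuits that occur.
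\end{proof}

Let $V$ be the rational vector space spanned by the $\Gamma$-orbits of circuits in $\calc$, with $\bar c=-c$. Let $W\subset V$ be spanned by the boundaries of proper $\calc$-patterns. Since $\calq$ is finite, there are proper $\calc$-patterns $A_0=A,A_1,\dots,A_m$, none a circuit, with
\begin{equation}\label{absorb}
W\cap\mathrm{span}\,\calq\ \subset\ \mathrm{span}\{\partial A_0,\dots,\partial A_m\}.
\end{equation}
Use $\Gamma$ to move the $A_j$ into disjoint small round discs, and let $A_*$ be their union.

If a circuit $c$ bounds an interstice of a pattern $P$ on its left, put
$$c^+=\{x\in\Pi_c\mid h_{U_c}(x)\geq1/2\}.$$
The closure of $c^+$ meets $\partial\HH$ in the interstice, and is a neighborhood of it in the closure of $\Pi_c$. Any other disc of $P$ lies properly in the complement of $U_c$, so the closed half-space over it misses $c^+$. If $P$ is not a circuit, distinct interstices have disjoint domains $U_c$ that are not opposite, so their sets $c^+$ are disjoint. By \emph{truncating} at $c$ we mean deleting the part of $c^+$ where $h_{U_c}>1/2$. This leaves a compact \emph{boundary of type $c$}. Boundaries of types $c$ and $\bar c$ can be glued, and near the seam the result is isometric to an open subset of $\HH/W_c$. For this it does not matter whether the level set is smooth or connected.

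The \emph{core} of $A_j$ is $\Pi_{A_j}$, truncated at every interstice. It is compact, and it lies over the small disc containing $A_j$. So the cores are disjoint subsets of $\Pi_{A_*}$. Fix $R$ so that the open $R$-ball about $x_0$ contains them and meets every face of $\Pi_{A_*}$.

\subsection{A random family of mirrors}
Give $(\mathrm{SL}_2(\C)\times H)/\Gamma$ its invariant probability measure, and fix a small neighborhood $U$ of the identity in $H$. For a coset $z$, each $(g,h)\in z$ with $h\in U$ determines a \emph{copy} $gA_*$, with \emph{center} $gx_0$. The planes of the copies are the \emph{mirrors} of $z$. They form a locally finite family that depends $\mathrm{SL}_2(\C)$-equivariantly on $z$.

\begin{lemma}\label{mirrors}
If $U$ is small enough, the circles of distinct mirrors are disjoint or orthogonal, and no three meet pairwise. The $R$-balls about the centers are disjoint, and each meets only the mirrors of its own copy. The expected number of centers in a set is a positive constant times its volume.
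\end{lemma}

\begin{proof}
Two copies differ by some $\gamma\in\Gamma$ whose $H$-component lies in $U^{-1}U$. Let $v$ and $v'$ be vectors of $A_*$. The number $\langle\gamma v,v'\rangle-\langle v,v'\rangle$ has bounded denominator outside $S$, and is small at every place of $S$ but the given real one. If the circles of $\gamma v$ and $v'$ meet, it is bounded there too, so it vanishes by the product formula. Then either $v$ and $v'$ are orthogonal, or $v=v'$ and the two circles are tangent or equal. Tangency is excluded by admissibility. Three mirrors that cross pairwise would give a triangle in $A_*$.

In the same way, if the plane of $\gamma v$ meets the $R$-ball about $x_0$ then $\gamma v=v$, and if $d(\gamma x_0,x_0)\leq2R$ then $\gamma=1$. The last assertion follows from the invariance of the measure.
\end{proof}

A coset $z=(g,h)\Gamma$ carries its own translates $(g,h)Z$ and $g\calc$. Applying Lemma \ref{push}(1) to $\HH\times\{y_0\}$, we can label every element of $\mathrm{SL}_2(\C)$ by an element of $z$. Labels of elements a bounded distance apart differ by one of finitely many members of $\Gamma$. By $(*)$, the nearby mirrors lie in finitely many positions relative to the label. These finite sets do not depend on $z$. We make all choices measurably in $z$.

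We will look at the mirrors inside a handlebody of large volume and small boundary.

\begin{lemma}\label{Schottky}
There are Schottky groups $\Delta_n<\mathrm{SL}_2(\C)$ of rank two, invariant cocompact sets $C_n\subset\HH$, and invariant triangulations of $\Omega(\Delta_n)$, with elements $g_v\in\mathrm{SL}_2(\C)$ assigned equivariantly to the vertices, such that:
\begin{enumerate}
\item $\mathrm{vol}(C_n/\Delta_n)\to\infty$, while the number of orbits of vertices is constant;
\item as $n\to\infty$, the images under $g_v^{-1}$ of the stars converge to finitely many model stars in $\{|w|<1/2\}$;
\item $g_v^{-1}C_n$ misses the half-space over the unit disc; and
\item $\partial C_n$ lies within a distance independent of $n$ from the points $g_vx_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are closed manifolds $M_n$ of Heegaard genus two whose simplicial volumes tend to infinity, for instance long fillings of two-bridge knots with many twist regions \cite{La}. Write $M_n$ as the union of a fixed handlebody and a handlebody $H_n$, along a fixed Riemann surface $\Sigma$. By Koebe's retrosection theorem, $H_n=N(\Delta_n)$ for a Schottky group with conformal boundary $\Sigma$. The developing maps of the resulting projective structures on $\Sigma$ are injective on discs of a fixed radius. By Nehari's bound on the Schwarzian derivative, we may pass to a subsequence along which these structures converge.

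A projective structure determines the hyperbolic metric near the conformal boundary, continuously. Hence the ends beyond a fixed, sufficiently distant Epstein surface \cite{Ep} converge smoothly. Let $C_n/\Delta_n$ be the compact part cut off by this surface. Interpolating across a collar to a metric on the fixed handlebody gives $M_n$ a metric of uniformly bounded curvature, with volume at most $\mathrm{vol}(C_n/\Delta_n)$ plus a constant. Simplicial volume is at most a constant times volume under a curvature bound \cite{Gr}, so $\mathrm{vol}(C_n/\Delta_n)\to\infty$. For the remaining statements take one sufficiently fine triangulation of $\Sigma$, and let the $g_v^{-1}$ be converging projective charts about its vertices.
\end{proof}

Below, \emph{bounded} means independently of $z$ and of $n$, for $n$ large. Given $z$, keep only the mirrors that meet $C_n$. Label the $g_v$, equivariantly for the action of $\Delta_n$ on pairs $(v,z)$. By (2) and (3), a mirror whose circle comes near the star of $v$ passes a bounded distance from $g_vx_0$. So Lemma \ref{net} applies with finite sets independent of $n$ and $z$. Its pattern, together with the circles of the mirrors, cuts $\Omega(\Delta_n)$ into regions that lie in finitely many positions relative to nearby labels. Subdivide these by Lemma \ref{finite list}, using one fixed subdivision for each position.

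The mirrors cut $\HH$ into chambers. Each chamber has a pattern $P$, possibly infinite. It consists of the discs behind the walls of the chamber and the added discs that bound its regions. The interstices of $P$ in $\Omega(\Delta_n)$ have circuits in $\calq$. Truncate $\Pi_P$ at all of them, and let $O(z)$ be the disjoint union of the results over all chambers, with all faces mirrored. Then $O(z)$ depends $\Delta_n$-equivariantly on $z$ and does not accumulate on $\Omega(\Delta_n)$. A bounded number of interstices lie near each star.

The half-spaces over the added discs miss $C_n$. The sets $c^+$ lie in finitely many positions relative to labels, so they meet $C_n$ only within a bounded distance of the points $g_vx_0$. Call a copy \emph{deep} if its center lies in $C_n$, farther than a suitable constant from all these points. By (4), its $R$-ball then lies in $C_n$, and the intersection of this ball with the polyhedron of the copy lies in the interior of $O(z)$. By (1) and Lemma \ref{mirrors}, the expected number of deep copies in a fundamental domain for $\Delta_n$ tends to infinity.

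\subsection{A finite gluing}

\begin{proof}[Proof of Proposition \ref{closing up}]
Fix a large $n$. Choose free generators $a_1,a_2$ of $\Delta_n$, and a fundamental domain in $\HH\cup\Omega(\Delta_n)$ bounded by disjoint discs $E_1$, $E_2$, $a_1E_1$ and $a_2E_2$. Let $\ell(z)\in\mathrm{SL}_2(\C)$ be the first coordinate of a label for the identity, with very small $\epsilon$. The four discs
$$E_j(z)=\ell(z)E_j\qquad\text{and}\qquad a_jE_j(a_j^{-1}z),\qquad j=1,2,$$
are the \emph{faces} of a slightly perturbed domain, the \emph{tile} of $z$. Choose a base point on the boundary of each type $c\in\calq$. This gives a base point to each interstice, and we use the center as the base point of a copy. We may assume that the $E_j$ miss the $\Gamma$-orbits of all these points.

Decorate the tile with all the mirrors, deleted sets and balls of deep copies whose convex hulls meet it, together with their base points. Decorate each face in the same way. All the labels involved lie at a distance from the identity that depends only on $n$. So after applying $\ell(z)^{-1}$ there are only finitely many decorated tiles. Let $e(z)\in V$ be the sum of the circuits whose base points lie in the tile.

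\begin{claim}
There are measurable functions $w_1,w_2$ with finitely many values in $V/W$, such that $e(z)\equiv\sum_j\big(w_j(z)-w_j(a_j^{-1}z)\big)$ modulo $W$.
\end{claim}

Consider the pattern $P$ of a chamber. The complement of its open discs consists of the interstices in $\Omega(\Delta_n)$ and some limit points of $\Delta_n$. On this set define a function $f$, equal to $1$ on the side of $E_j(z)$ that contains the tile and to $0$ on the other. Here each interstice is counted on the side of its base point. Then $f$ is locally constant.

The two circles of an edge of $P$ cross at two points. Give the edge the difference of the values of $f$ there, left minus right. A circle of an edge with nonzero coefficient meets $\partial E_j(z)$ or bounds an interstice near it, so it is one of finitely many relative to $\ell(z)$. The jumps of $f$ around any circle sum to zero. We have thus defined a $1$-cycle in a finite subpattern. Write it as a combination of circuits. By Lemma \ref{span}, the class of this combination in $V/W$ depends only on the $1$-cycle, and does so linearly. Let $w_j(z)$ be the sum of these classes over the finitely many chambers that contribute.

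The same construction takes a constant function to $0$, and takes the indicator function of an interstice to its circuit. Up to a constant, the indicator function of the tile is the sum over $j$ of the function for $E_j(z)$ minus the translate by $a_j$ of the function for $E_j(a_j^{-1}z)$. The claim follows.

Add the value of $w_j$ to the decoration of each face. Since $a_j$ preserves the measure, each decorated face occurs as $E_j(z)$ and as $a_jE_j(a_j^{-1}z)$ with equal probability. So the probabilities of the decorated tiles are a nonnegative solution of a finite system of homogeneous linear equations with integer coefficients. Take a nearby rational solution and clear denominators. We obtain a finite set of $k$ tiles whose faces can be matched in pairs, respecting decorations. Gluing them gives a complete hyperbolic handlebody, in which the decorations fit together. Cut along its mirrors and remove its deleted sets. The result is a compact orbifold $O$, locally isometric to the $O(z)$, whose boundaries have types in $\calq$.

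Let $e\in V$ be the sum of these types. By the claim $e\in W$, and the number of terms of $e$ is at most a bounded multiple of $k$. By (\ref{absorb}),
$$e=\sum_{j=0}^m t_j\,\partial A_j,$$
where the $t_j$ are rational and $|t_j|/k$ is bounded. On the other hand, the number of deep copies in $O$, divided by $k$, tends to infinity with $n$. Choose $n$ so that there are more than $\sum|t_j|$ of them. After replacing $O$ by a disjoint union of copies of itself, we may assume that the $t_j$ are integers.

If $t_j>0$, remove the interior of the core of $A_j$ from $t_j$ deep copies. This creates boundaries whose types sum to $-t_j\partial A_j$. If $t_j<0$, add $|t_j|$ cores of $A_j$ as new components. At least one deep copy is left untouched. The boundary types now sum to zero in $V$, so those of two copies of the result can be paired, each $c$ with a $\bar c$. Glue them. We obtain a compact hyperbolic orbifold without boundary. The component that contains the untouched copy is the quotient of $\HH$ by a cocompact lattice, and this lattice contains a conjugate of $W_A$.

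By separability \cite{Ag} and \cite{Sc}, a convex neighborhood of the convex core of $\HH/W_A$ embeds in a finite cover of this orbifold. Its boundary is quasi-Fuchsian, so the group of the cover splits into $W_A$ and finitely many other blocks. These form a balanced collection.
\end{proof}

\end{document}
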